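\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{lem}[Prop]{Lemma}
\newtheorem{Dfi}{Definition}
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Bk}{\mathcal{B}}
\newcommand{\St}{\mathcal{V}}
\newcommand{\Cn}{\mathbf{C}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{\textbf{Embeddedness of stable liquid-vapour interfaces:\\ all dimensions and Lipschitz potentials}}
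\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an incompressible liquid, modelled by a Caccioppoli set in $\R^{n+1}$, in stable equilibrium under surface tension and a potential $g$. Bellettini proved that the liquid-vapour interface is embedded when $n=2$ and $g$ is analytic. We prove embeddedness for every $n\geq2$ and every locally Lipschitz $g$, away from a singular set of dimension at most $n-7$. The result fails, already in $\R^3$, for every modulus of continuity weaker than the Lipschitz one. Stability under coalescence is required at all tangential contacts of two sheets and to order $n$; both requirements are shown to be necessary. Lipschitz potentials are not covered by the regularity theorems of Bellettini and Wickramasekera. We prove the regularity theorem that we need by a direct decay estimate for the density, using stability only under ambient diffeomorphisms.
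\end{abstract}

\section{Introduction}

A liquid that occupies a region $E\subset\R^{n+1}$, in a potential field $g$, has free energy
$$\En(E)=\Per_\Om(E)+\int_{E\cap\Om}g$$
in any open set $\Om$ that contains no solid support. An observable equilibrium is stationary and stable for $\En$ under deformations that preserve volume, but it need not be a minimiser. The natural class for $E$ is that of Caccioppoli sets, so the embeddedness of the interface has to be deduced from the equilibrium conditions.

Bellettini \cite{Bel} did this for $n=2$ and analytic $g$. He observed that ambient diffeomorphisms are not enough: they do not destabilise two sheets that touch along a curve or at a point, or several sheets that meet transversely along a curve. At these three structures he allowed further deformations, called coalescence and break-up, and he proved that the interface is then an embedded analytic surface. Higher dimensions and non-analytic potentials are left open in an appendix of \cite{Bel}. We settle both questions; the precise statement is Theorem \ref{thm:main}.

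\begin{theorem*}
Let $n\geq2$ and let $g$ be locally Lipschitz. If $E$ is in stable equilibrium in $\Om$, then its boundary in $\Om$ is an embedded $C^{2,\alpha}$ hypersurface, away from a closed set of dimension at most $n-7$ (empty if $n\leq 6$).
\end{theorem*}

The condition on $g$ is optimal. For any weaker modulus of continuity there is a stable equilibrium in $\R^3$ with infinitely many necks accumulating at a point (Theorem \ref{thm:sharp}). As in \cite{Bel}, we do not study the contact with the solid supports. For stable minimal hypersurfaces whose singular set is small a priori, that problem is treated in \cite{WZ} and \cite{BLPS}.

\medskip

The proof in \cite{Bel} rests on the theory of Bellettini and Wickramasekera \cite{BW}, \cite{BW1}, which extends \cite{Wic}. Its conclusions allow touching sheets, and two of its hypotheses are not available to us. First, the mean curvature must be prescribed by a $C^{1,\alpha}$ function. Second, touching sheets must be stable as an immersion, under variations that move them in opposite directions. Such variations are not induced by ambient vector fields (see also \cite[Section 2]{AMM}), and analyticity is used in \cite{Bel} to obtain this hypothesis. Theorem \ref{thm:reg} below removes both restrictions for boundaries of Caccioppoli sets. It also gives a partial answer to the question, raised in \cite{Bel}, of what follows from ambient stability alone. A further regularity theory for stable hypersurfaces of prescribed mean curvature is announced in \cite{BLPS}; we have not seen it.

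\subsection{Preliminary discussion of the proof}

The main work is the analysis of points near which the interface resembles an \emph{open book}, that is, a union of $m$ half-hyperplanes with a common boundary. Following \cite{Wic} and \cite{MW}, we work near such a point of least density, so that the nearby points $Z$ of the same kind have density at least $m/2$. Let $D(Z,\rho)$ be the excess of the area ratio in $B_\rho(Z)$ over that of the book. We show that $\sup_Z D(Z,\rho)$ decays like a power of $\rho$. If it did not, the interface would be conical about one point, up to an error much smaller than this supremum. A linearisation then shows that $D$ is much smaller than the supremum at that point, which is a contradiction. With this normalisation only homogeneous blow-ups appear, and no induction on the angles between the half-hyperplanes is needed.

The linearisation uses ideas from earlier work. The blow-up over a plane is modelled on those in \cite{Wic} and \cite{MW}. The blow-up around the common boundary, with its boundary conditions and test vector fields, is modelled on Simon's \cite{SimCyl} and uses the Hardt--Simon inequality \cite{HS}. That almost conical points span a subspace of almost invariance is familiar from quantitative stratification \cite{NV}. We do not use the theorems of \cite{Wic}, \cite{MW}, \cite{BW} or \cite{BW1}. Apart from basic varifold and elliptic theory, we quote only the Schoen--Simon theorem for minimal hypersurfaces \cite{SS}.

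\section{Equilibrium conditions and main results}

Throughout, $n\geq2$, $\Om\subset\R^{n+1}$ is open, $g:\Om\to\R$ is continuous, and the Caccioppoli set $E$ is identified with the set of its points of density $1$. We write
$$M=\overline{\p^*E}\cap\Om,\qquad \mu=\Hc^n|_{\p^*E\cap\Om},$$
and $\nu$ for the outer unit normal. The volume of the unit ball of $\R^n$ is $\omega_n$. Differences of energy or volume are computed in a bounded open set outside which the two sets agree. A point of $M$ is \emph{regular} if $M$ is an embedded $C^2$ hypersurface near it.

\subsection{Ambient deformations}

An \emph{ambient deformation} is a family $\psi_t$, $|t|<t_0$, of $C^1$ diffeomorphisms of $\Om$, equal to the identity for $t=0$ and outside a fixed compact set, such that $t\mapsto\psi_t$ is of class $C^2$ with values in $C^1$. Following \cite{Bel}, it is \emph{admissible} if it preserves the volume of liquid in each connected component of $\overline E\cap\Om$.

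In \cite{Bel} the regularity theory is applied to one component at a time. Correspondingly, we always assume that the components form a locally finite family. This is necessary for $M$ to be a hypersurface, and it excludes, for instance, disjoint balls that accumulate at a point. The first equilibrium condition is the following.

\begin{description}
\item[(i)] For every admissible ambient deformation,
$$\frac{d}{dt}\Big|_{t=0}\En(\psi_t(E))=0,\qquad \limsup_{t\to0}\frac{\En(\psi_t(E))-\En(E)}{t^2}\geq0 .$$
\end{description}
For $g\in C^1$ these are the usual conditions on the first and second variations.

\subsection{Coalescence and break-up}

We single out three local structures at a point $p\in M$.

\begin{description}
\item[(T)] $p$ is a \emph{touching point} if, in suitable coordinates and in a cylinder $U\subset\subset\Om$ centred at $p=0$, $M$ is the union of the graphs of two $C^2$ functions $u_1\leq u_2$ that agree only on a null set, with $u_i(0)=0$ and $Du_i(0)=0$.
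\item[(J)] $p$ is a \emph{junction point} if, in a neighbourhood $U\subset\subset\Om$, $M$ is the union of at least three (finitely many) $C^{1,\beta}$ hypersurfaces-with-boundary, for some $\beta>0$, with a common boundary $T\ni p$. Two of them are transverse at $p$, and away from $T$ they meet only at touching points.
\item[(C)] $p$ is a \emph{classical singularity} if it is a junction point and the hypersurfaces are disjoint away from $T$.
\end{description}
We denote by $\Sigma$ the closed set of points of $M$ that are neither regular nor touching.

\begin{Dfi}
Let $U$ be as in \textbf{(T)} or \textbf{(C)}. A coalescence or break-up deformation consists of $C^1$ embeddings $\Psi_t$ of the regular part of $M\cap U$ into $U$, and of Caccioppoli sets $E_t$, for $t\in[0,t_0)$, with the following properties. We have $\Psi_0=Id$ and $|\Psi_t-\Psi_s|\leq C|t-s|$. Outside a fixed compact subset of $U$, $\Psi_t=Id$ and $E_t=E$. The image of $\Psi_t$ is $\p^*E_t\cap U$, up to an $\Hc^n$-null set.
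\end{Dfi}

Thus, as in \cite{Bel}, the interface is cut along singular points and then moved at bounded speed without self-intersections. The second equilibrium condition is the following.

\begin{description}
\item[(ii)] For every coalescence or break-up deformation with $|E_t\cap U|$ constant,
$$\limsup_{t\to0^+}\frac{\En(E_t)-\En(E)}{t}\geq0\ \text{ in case \textbf{(C)}},\qquad \limsup_{t\to0^+}\frac{\En(E_t)-\En(E)}{t^n}\geq0\ \text{ in case \textbf{(T)}}.$$
\end{description}
In particular, (ii) holds if no such deformation lowers the energy for all small $t>0$.

\subsection{Statement of the results}

\begin{thm}\label{thm:main}
Let $g$ be locally Lipschitz and let $E$ satisfy (i) and (ii). Then $\p^*E\cap\Om$ is an embedded hypersurface of class $C^{2,\alpha}$ for every $\alpha<1$, and it is smooth or analytic if $g$ is. Its mean curvature vector is $(g-\lambda)\nu$, with $\lambda$ locally constant on $M$. The set $M\setminus\p^*E$ is closed in $\Om$; it is empty if $n\leq6$, discrete if $n=7$, and of Hausdorff dimension at most $n-7$ if $n\geq8$.
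\end{thm}

\begin{thm}\label{thm:reg}
Let $g$ be locally Lipschitz and let $E$ satisfy (i). In any open subset of $\Om$ that contains no junction point, $\Sigma$ is empty if $n\leq6$, discrete if $n=7$, and of Hausdorff dimension at most $n-7$ if $n\geq 8$.
\end{thm}

The bound $n-7$ is attained by the Simons cone and by cylinders over it, which minimise perimeter \cite{BDG}. The hypotheses are sharp in the following sense.

\begin{thm}\label{thm:sharp}
\begin{enumerate}
\item Let $\omega$ be a concave modulus of continuity with $\omega(t)/t\to\infty$ as $t\to0$. For every $n\geq2$ there are a potential $g$, with local modulus of continuity $C\omega$, and a set $E$ satisfying (i) and (ii), such that $\Sigma$ is an $(n-2)$-plane.
\item There are $g\in C^\infty(\R^3)$ and a set $E$ satisfying (i) whose singular set is a Cantor set of touching points.
\item For $g=0$, two tangent unit balls satisfy (i) near the point of contact. They also satisfy (ii) if $t^n$ is replaced by $t^k$, for any $k<n$.
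\end{enumerate}
\end{thm}

\begin{oss}[comparison with \cite{Bel}]
For $n=2$, (ii) is a second order condition at bounded speed, as in \cite{Bel}. There, however, it is imposed on touching sheets only when the contact set is a curve or a point. If $g$ is analytic the contact set is analytic, so one of these two cases occurs near every touching point, and Theorem \ref{thm:main} recovers the result of \cite{Bel}. The second example above has none of the three structures of \cite{Bel}, so for smooth $g$ one must allow coalescence at general touching points. The third example shows that for $n\geq3$ a second order condition at bounded speed is not enough. A second order condition with speeds bounded in $W^{1,2}$ does suffice, as suggested in \cite{Bel}; see Remark \ref{oss:speed}.
\end{oss}

\begin{oss}
The inequality in (i) is used only for deformations supported away from $\Sigma$. In Theorem \ref{thm:main} it is therefore needed only on the embedded part of $M$.
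\end{oss}

\noindent\textit{Summary of the proof of Theorem \ref{thm:main}.} In Section \ref{sec:mult} we remove the volume constraint and identify $\p^*E\cap\Om$ with the regular part of $M$. In Section \ref{sec:coal} we use (ii) to exclude touching points and classical singularities. There are then no junction points, and Theorem \ref{thm:main} follows from Theorem \ref{thm:reg}, which is proved in Sections \ref{sec:comp}--\ref{sec:final}. Theorem \ref{thm:sharp} is proved in the appendix.

\section{Removing the volume constraint}\label{sec:mult}

From here to the end of Section \ref{sec:final}, $g$ is locally Lipschitz and (i) holds. We write $A$ for the second fundamental form and $\nabla$ for the tangential gradient.

\begin{Dfi}
Fix $K\geq1$. We call $M$ a $\Lambda$-boundary in an open set $U$ if $\mu(B_\rho(X))\leq K\omega_n\rho^n$ for all balls in $U$ and, for a function $h$ with $|h|\leq\Lambda$ and $\Lip h\leq\Lambda^2$,
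\begin{align}
\int\dv_MY\,d\mu&=\int h\,Y\cdot\nu\,d\mu &&\text{for } Y\in C^1_c(U;\R^{n+1}),\label{eq:first}\\
\int|A|^2(Y\cdot\nu)^2d\mu&\leq\int\big(|\nabla(Y\cdot\nu)|^2+\Lambda^2(Y\cdot\nu)^2\big)d\mu &&\text{for } Y\in C^\infty_c(U\setminus\Sigma;\R^{n+1}).\label{eq:second}
\end{align}
\end{Dfi}

The rescaled set $(M-Z)/\rho$ is then a $\Lambda\rho$-boundary. We denote its measure by $\mu_{Z,\rho}$.

\begin{Prop}\label{prop:mult}
Every $p\in M$ has a neighbourhood in which $M$ is a $\Lambda$-boundary, for some $K$ and $\Lambda$, with $h=\lambda-g$ for some $\lambda\in\R$. The regular part of $M$ is $\p^*E\cap\Om$, it is of class $C^{2,\alpha}$, and $\Hc^n(M\setminus\p^*E)=0$.
\end{Prop}

\begin{proof}
We argue as in \cite{BdC} and \cite{Bel}. Let $B$ be a ball centred at $p$ that meets only one component of $\overline E\cap\Om$. Fix $Y_0\in C_c^\infty(B;\R^{n+1})$ with $\int Y_0\cdot\nu\,d\mu=1$. Given $Y$ supported in $B$, the implicit function theorem gives an admissible deformation
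$$\psi_t=Id+tY+s(t)Y_0,\qquad s(t)=-t\int Y\cdot\nu\,d\mu+O(t^2).$$
Stationarity gives \eqref{eq:first} in $B$, where $\lambda$ is the first variation of $\En$ along $Y_0$. By the monotonicity formula the area ratios are locally bounded and the density is at least $1$ on $M$, so $\Hc^n(M\setminus\p^*E)=0$. Points of $\p^*E$ have density $1$, so they are regular by Allard's theorem \cite{All} and Schauder theory, which also gives the higher regularity. Conversely, near a regular point exactly one side of $M$ lies in $E$.

Let $J=\En-\lambda|\cdot|$. The function $s\mapsto J((Id+sY_0)(E))$ is $C^{1,1}$ and has zero derivative at $0$, so
\begin{equation}\label{eq:restore}
|J((Id+sY_0)(E))-J(E)|\leq Cs^2 .
\end{equation}
Now choose $Y_0$ supported near a regular point other than $p$. Let $U\subset\subset B$ be a ball around $p$ disjoint from $\spt Y_0$, and let $Y\in C_c^\infty(U\setminus\Sigma;\R^{n+1})$. The set $M\setminus\Sigma$ is a $C^2$ immersion with mean curvature $\dv_M\nu=h$. Its image under $Id+tY$ is the normal graph of a function $f_t$, with $f_t/t\to f=Y\cdot\nu$ in $C^1$. Up to $o(t^2)$, the area increases by $\int hf_t+\frac{t^2}2\int(|\nabla f|^2+(h^2-|A|^2)f^2)$, while $\int_Eh$ increases by at least $\int hf_t+\frac{t^2}2\int(h^2-\Lip h)f^2$. Together with \eqref{eq:restore}, condition (i) gives
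$$0\leq\int\big(|\nabla f|^2-|A|^2f^2+(\Lip h)f^2\big)d\mu+C\Big(\int f\,d\mu\Big)^2 .$$
The Cauchy--Schwarz inequality now yields \eqref{eq:second}.
\end{proof}

\begin{lem}\label{lem:graphs}
Suppose that, in a cylinder, a $\Lambda$-boundary is the union of the graphs of $C^2$ functions $u_1\leq\dots\leq u_q$ over a ball, any two of which agree only on a null set. Then the cylinder contains no point of $\Sigma$.
\end{lem}

\begin{proof}
The region below $u_1$ lies in $E$ or in its complement, and the two phases alternate wherever the graphs are distinct. Hence
\begin{equation}\label{eq:pmc}
-\dv\frac{Du_j}{\sqrt{1+|Du_j|^2}}=\pm(-1)^jh(\cdot,u_j),
\end{equation}
with the same sign $\pm$ for all $j$. Since $h$ is Lipschitz, the strong maximum principle gives $u_j<u_{j+2}$. So at most two graphs pass through any point.
\end{proof}

\section{Ruling out (T) and (C)}\label{sec:coal}

Both constructions adapt those of \cite{Bel}. In each we first decrease $J=\Per-\int h$. We then restore the volume by $Id+sY_0$, with $Y_0$ supported near a regular point in $U$ that has not been moved. By \eqref{eq:restore}, correcting a volume error $s$ costs $O(s^2)$. After the correction, $J$ and $\En$ have changed by the same amount.

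\begin{Prop}
At a touching point there is a volume-preserving coalescence or break-up deformation with $\En(E_t)\leq\En(E)-2\omega_nt^n+Ct^{n+2}$.
\end{Prop}

\begin{proof}
Passing to the complement, which changes the sign of $h$, we may assume that $E\cap U=\{u_1<z<u_2\}$. Write points as $(r\vartheta,z)$, with $\vartheta\in S^{n-1}$. Then $|\p_ru_i|\leq Cr$ and $|\nabla_\vartheta u_i|\leq Cr^2$. Fix a smooth $\chi_0:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,1)$, with $|\chi_0'|\leq2$. For small $\rho$ and $0\leq t\leq\rho/3$ set
$$\chi(r)=\chi_0(r/\rho),\qquad R=r+t\chi(r),\qquad \Psi_{t,\rho}(r\vartheta,z)=(R\vartheta,z).$$
We have $R_r=\p_rR\in[\frac13,\frac53]$, and $R$ maps $(0,\rho)$ onto $(t,\rho)$. So $\Psi_{t,\rho}$ is a diffeomorphism of $\{r>0\}$ onto $\{r>t\}$. Let $E_{t,\rho}$ be obtained by applying it to $E\cap U$. Its perimeter in $U\cap\{r<\rho\}$ is $2\omega_n(\rho^n-t^n)+a(t)$, where
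$$a(t)=\sum_{i=1}^2\int_{S^{n-1}}\int_0^\rho\big(\sqrt{1+Q_i}-1\big)R^{n-1}R_r\,dr\,d\vartheta,\qquad Q_i=\frac{(\p_ru_i)^2}{R_r^2}+\frac{|\nabla_\vartheta u_i|^2}{R^2}.$$
Since $r\leq R\leq\rho$, for $j\leq2$ we have $|\p_t^jQ_i|\leq Cr^2R^{-j}$ and $|\p_t^j(R^{n-1}R_r)|\leq CR^{n-1-j}$. Hence $|a''|\leq C\rho^n$. The function $b(t)=\int_{E_{t,\rho}\cap U}h$ has derivative
$$b'(t)=\sum_{i=1}^2(-1)^{i+1}\int_{S^{n-1}}\int_0^\rho h(R\vartheta,u_i(r\vartheta))\,\chi\,\p_ru_i\,R^{n-1}\,dr\,d\vartheta,$$
so $\Lip b'\leq C\rho^n$. The same formula with $h=1$ bounds the change of volume by $C\rho^{n+1}t$.

The number $a'(0)-b'(0)$ is the first variation of $J$ along $\chi\p_r$. It vanishes by \eqref{eq:first}, because cutting this field off in $\{r<\tau\}$ produces an error $O(\tau^{n-1})$. After the volume is restored, the change of energy is therefore at most
\begin{equation}\label{eq:hole}
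-2\omega_nt^n+C\rho^nt^2 ,
\end{equation}
with $C$ independent of $t$ and $\rho$. Take $\rho=3t$. The family $\Psi_{t,3t}$ has speed at most $\sup_\sigma|\chi_0(\sigma)-\sigma\chi_0'(\sigma)|\leq3$.
\end{proof}

\begin{oss}\label{oss:speed}
For $n=2$ we may instead fix a small $\rho$ in \eqref{eq:hole}. The resulting deformation is smooth in $t$, with the initial velocity $\chi\p_r$ used in \cite{Bel}, and it lowers the energy to second order. For $n\geq3$, put $t=\tau^{2/n}$ in $\Psi_{t,3t}$. The energy then drops by at least $(2\omega_n+o(1))\tau^2$, and the velocity $v=\p_\tau\Psi_{t,3t}$ satisfies $\int(|v|^2+|\nabla v|^2)d\mu\leq C(dt/d\tau)^2t^{n-2}\leq C$.
\end{oss}

\begin{Prop}
At a classical singularity there is a volume-preserving coalescence or break-up deformation with $\En(E_t)\leq\En(E)-ct$, for some $c>0$.
\end{Prop}

\begin{proof}
The tangent cone at $p$ is stationary and not flat. So two consecutive sheets $L_1,L_2$ bound a wedge $W$ whose opening angle at $p$ lies in $(0,\pi)$. Let $\tau_1,\tau_2$ be their inward conormals along $T$, and let $e=\tau_1(p)+\tau_2(p)$. Take a smooth $\zeta\geq0$ with $\zeta(p)=1$ and small support. Then $\psi_t=Id+t\zeta e$ maps $W$ into itself for small $t\geq0$. Move $L_1\cup L_2$ by $\psi_t$ and leave the other sheets fixed, so that the two phases are exchanged in $W\setminus\psi_t(W)$. By the divergence theorem on $L_1$ and $L_2$, whose mean curvature is $h$, the derivative of $J$ at $t=0^+$ is $-\int_T\zeta\,e\cdot(\tau_1+\tau_2)\,d\Hc^{n-1}<0$. Restoring the volume costs $O(t^2)$.
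\end{proof}

\section{Compactness away from open books}\label{sec:comp}

We now begin the proof of Theorem \ref{thm:reg}. The constant $K$ is fixed, and all varifolds below have area ratios at most $K$. We identify a varifold with its weight measure, write $\Theta$ for density, and set
$$\dd(\mu,\mu')=\sup\Big\{\int w\,d\mu-\int w\,d\mu':\ w\in C^1_c(B_{30}),\ |Dw|\leq1\Big\}.$$

We use the following standard facts (\cite{All}, \cite{SimNotes}, \cite{Whi}). A sequence of $\Lambda_k$-boundaries with $\Lambda_k\to0$ subconverges to a stationary integral varifold. The supports converge, and density is upper semicontinuous along the sequence. The \emph{spine} of a stationary cone, which is the set of its points of maximal density, is the subspace of translations that preserve the cone. By Almgren's stratification, the points at which every tangent cone has a spine of dimension at most $j$ form a set of dimension at most $j$.

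An \emph{open book} is a nonzero stationary integral cone whose spine has dimension at least $n-1$. It is a sum of $m$ half-hyperplanes, its \emph{pages}, counted with multiplicity, and it has density $m/2$ at the vertex. It is \emph{flat} if it is a multiple of a hyperplane. Let $\Bk$ be the compact set of open books with vertex $0$.

Let $\St$ be the class of stationary integral varifolds that have stable regular part and $\Hc^{n-2}$-null singular set. In a ball, the complement of such a singular set is simply connected, so the regular part is two-sided.

\begin{theorem*}[Schoen--Simon \cite{SS}]
The singular set of $V\in\St$ has dimension at most $n-7$, and is empty if $n\leq 6$. If $V_k\in\St$ and $V_k\to V$, then $V\in\St$. Near each regular point of $V$, for large $k$, $\spt V_k$ is a union of disjoint smooth graphs that converge smoothly to $\spt V$.
\end{theorem*}

We record three consequences.

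\begin{description}
\item[(S1)] An element of $\St$ in $\R^{n+1}$ with a flat tangent cone at infinity is a sum of parallel hyperplanes. Indeed, smooth convergence of the blow-downs forces $A\equiv0$.
\item[(S2)] There is $\delta_0=\delta_0(n,K)>0$ such that every cone $\Cn\in\St$ with $\dd(\Cn,\Bk)\leq\delta_0$ is flat. Otherwise non-flat cones in $\St$ converge to an open book. This book lies in $\St$, so it is flat, and then the cones are eventually smooth at the vertex.
\item[(S3)] A stationary integral cone that belongs to $\St$ away from its spine is an open book or belongs to $\St$. Only a spine of dimension $n-2$ has to be excluded. In that case the cone is smooth off the spine, since a singular point there would generate a singular set of dimension $n-1$. The link of its cross-section is then one great circle, so the cone is flat, a contradiction.
\end{description}

For a $\Lambda$-boundary $M$ we define
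$$S^*=\Big\{Z\in\Sigma:\ \limsup_{\rho\to0}\dd(\mu_{Z,\rho},\Bk)\leq\delta_0\Big\},\qquad S=\overline{S^*}\subset\Sigma .$$
When $M_k\to V$, we call $X\in\spt V$ a \emph{graphical point} if it is a regular point of $V$ and, near $X$ and for large $k$, $M_k$ is a union of graphs as in Lemma \ref{lem:graphs} that converge in $C^2$ to $\spt V$.

\begin{Prop}\label{prop:comp}
Let $M_k$ be $\Lambda_k$-boundaries with $\Lambda_k\to0$ that converge to $V$ in $U$. Suppose that each compact subset of $U$ is disjoint from $S(M_k)$ for large $k$. Then $V\in\St$, and every regular point of $V$ is graphical.
\end{Prop}

\begin{proof}
We use a blow-up argument, in the spirit of \cite{BCW}. Call any such $V$ a \emph{limit}. Tangent cones of limits are limits, by a diagonal argument. We prove the following by induction on $m$; it is vacuous for $m\leq1$.

\smallskip
$(P_m)$ \emph{If a tangent cone of a limit at $X$ is an open book with $m$ pages, then $X$ is graphical.}
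\smallskip

\textit{Step 1. If $(P_{m'})$ holds for all $m'<m$, every limit $V$ belongs to $\St$ in the open set $\{\Theta<m/2\}$.} At a singular point in this set no tangent cone is an open book. A tangent cone with a spine of dimension $n-2$ would be smooth off the spine, by the statements $(P_{m'})$, which is impossible as in (S3). By stratification the singular set is $\Hc^{n-2}$-null. The regular points are graphical, so \eqref{eq:second} passes to the limit and gives stability. In particular, the proposition follows once all the $(P_m)$ are proved.

\textit{Step 2.} Assume $(P_{m'})$ for $m'<m$, and suppose that $(P_m)$ fails at $X$. If, in some neighbourhood of $X$ and for all large $k$, $\Sigma(M_k)$ were empty and $|A|$ uniformly bounded, then $X$ would be graphical. Indeed, $M_k$ would consist of boundedly many discs that do not cross. By Schauder estimates these converge in $C^2$ to minimal discs, which are locally equal or disjoint by the maximum principle. So, along a subsequence, there are $X_k\in M_k$ with $X_k\to X$ and one of the following properties.
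\begin{itemize}
\item[(a)] $X_k\in\Sigma(M_k)$.
\item[(b)] $\lambda_k=|A|(X_k)\to\infty$ and, for some $R_k\to\infty$, we have $\Sigma(M_k)=\emptyset$ and $|A|\leq2\lambda_k$ in $B_{R_k/\lambda_k}(X_k)$. (This is the usual point selection.)
\end{itemize}

Let $V'$ be a limit of $(M_k-X_k)/\rho_k$, for any $\rho_k\to0$. By monotonicity, its density at infinity is at most $m/2$. Either all its densities are less than $m/2$, or it is a translated cone whose spine is $\{\Theta=m/2\}$. By Step 1 and (S3),
\begin{equation}\label{eq:dich}
V'\in\St,\quad\text{or } V' \text{ is a translate of an open book with $m$ pages.}
\end{equation}

\textit{Step 3.} The function $f_k(\rho)=\dd((\mu_k)_{X_k,\rho},\Bk)$ is continuous. By the assumption on $X$, there are $\sigma_k\to0$ with $f_k(\sigma_k)\to0$. In case (b) we choose them so that $\sigma_k\lambda_k\to\infty$.

There are also $s_k<\sigma_k$ with $f_k(s_k)>\delta_0$, and with $s_k\lambda_k\to\infty$ in case (b). In case (a) this holds because $X_k\notin S^*(M_k)$. In case (b), the limit at scale $1/\lambda_k$ is smooth, with $|A|(0)=1$. It lies in $\St$ by \eqref{eq:dich}, so by (S1) and (S2) its tangent cones at infinity have distance greater than $\delta_0$ from $\Bk$. A diagonal argument gives $s_k$.

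Let $\rho_k$ be the largest number in $(s_k,\sigma_k)$ with $f_k(\rho_k)=\delta_0$, and let $V'$ be a limit at this scale. Then $0\in\spt V'$ and $\dd(V',\Bk)=\delta_0$. Moreover $\sigma_k/\rho_k\to\infty$, since otherwise $V'$ would agree with an element of $\Bk$ in $B_{30}$. So the tangent cones of $V'$ at infinity lie within $\delta_0$ of $\Bk$. By \eqref{eq:dich}, (S2) and (S1), $V'$ is a sum of parallel hyperplanes or a translated open book. Since $V'\notin\Bk$, near the origin $V'$ is a hyperplane with multiplicity less than $m/2$. By induction, the origin is a graphical point. Hence $X_k\notin\Sigma(M_k)$ for large $k$, and $\rho_k|A|(X_k)\to0$. This contradicts both (a) and (b).
\end{proof}

\section{Decay of the density excess}\label{sec:decay}

In this section $m$ is an integer, and the $\Lambda$-boundaries considered satisfy $\Theta\geq m/2$ on $S$. For $Z\in S$ define
$$D(Z,\rho)=\omega_n\Big(\Theta(Z)-\frac m2\Big)+\int_{B_\rho(Z)}\frac{|(X-Z)\cdot\nu|^2}{|X-Z|^{n+2}}\,d\mu(X).$$

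\begin{Prop}\label{prop:decay}
There is $\kappa=\kappa(n,K)\in(0,\frac1{10})$ with the following property. Let $M$ be a $\Lambda$-boundary in $B_{30}$, with $0\in S$ and $\Theta\geq m/2$ on $S$. If $\Lambda+\dd(\mu,\Cn)\leq\kappa$ for some $\Cn\in\Bk$ with $m$ pages, then
$$D(0,20\kappa)\leq(1-\kappa)\sup_{Z\in S\cap B_1}D(Z,20)+\Lambda/\kappa .$$
\end{Prop}

\subsection{Consequences of the first variation}

Let $\Lambda\rho\leq1$. The monotonicity formula states that
\begin{equation}\label{eq:mono}
\Big|\rho^{-n}\mu(B_\rho(Z))-\frac m2\omega_n-D(Z,\rho)\Big|\leq C\Lambda\rho .
\end{equation}
For $w\in C^1_c(B_R)$ with $R\leq30$, we have $\rho\p_\rho\int w\,d\mu_{Z,\rho}=-\int(nw+X\cdot Dw)\,d\mu_{Z,\rho}$, and
\begin{equation}\label{eq:radial}
\dv_M(wX)=nw+X\cdot Dw-(X\cdot\nu)(Dw\cdot\nu).
\end{equation}
So \eqref{eq:first} and the Cauchy--Schwarz inequality give, for $\rho'<\rho$,
\begin{equation}\label{eq:drift}
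\Big|\int w\,d\mu_{Z,\rho}-\int w\,d\mu_{Z,\rho'}\Big|\leq C\,(\Lip w)\,D(Z,R\rho)^{1/2}\log(\rho/\rho').
\end{equation}
By approximation this holds for Lipschitz $w$.

Write $X=(x',z)\in\R^n\times\R$, so that $|\nabla z|^2=1-\nu_z^2$. For concentric balls and $c\in\R$, the mean value inequality and the Caccioppoli inequality (\cite[Sections 17, 18, 22]{SimNotes}) give
\begin{align}
\sup_{M\cap B_\rho}|z-c|&\leq C\rho^{-n}\int_{B_{2\rho}}|z-c|\,d\mu+C\Lambda\rho^2,\label{eq:height}\\
\int_{B_\rho}|\nabla z|^2d\mu&\leq C\rho^{n-2}\Big(\sup_{M\cap B_{2\rho}}|z|+\Lambda\rho^2\Big)^2.\label{eq:cacc}
\end{align}

We also need a version of a lemma from Allard's proof of integrality \cite[Section 6]{All}.

\begin{lem}\label{lem:line}
Let $M_k\to V$ be $\Lambda_k$-boundaries with $\Lambda_k\to0$. Let $X_k^1,\dots,X_k^N\in M_k$ be distinct points on a vertical line, all converging to $X$. Suppose that, for some $\rho_0>0$ and each $i$,
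$$\sup_{\rho\leq\rho_0}\rho^{-n}\int_{B_\rho(X_k^i)}|\nabla z|^4d\mu_k\to0 .$$
Then $V$ has density at least $N$ at $X$.
\end{lem}

\begin{proof}
For $N=1$ this is upper semicontinuity. For $N>1$, rescale about $X_k^1$ so that the set of points has diameter $1$, and pass to a limit $V'$. It is stationary and has horizontal tangent planes, so it is invariant under horizontal translations. The points converge to at least two distinct points on a vertical line. By induction, the density of $V'$ at each of these, and so on the horizontal hyperplane through it, is at least the number of points converging to it. Hence $V'$ has density at least $N$ at infinity, and monotonicity gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}

Suppose that the statement fails for $\kappa=1/k$ and boundaries $M_k$, with sets $S_k$ and excesses $D_k$. We pass to subsequences without comment. We may assume that $m$ is fixed and that $\mu_k\to\Cn$, an open book with $m$ pages. We may also assume that the sets $S_k$ converge in $B_1$, in the sense of Kuratowski, to a relatively closed set $\Gamma\ni0$. All limit points of $S_k$ lie on the spine of $\Cn$, by upper semicontinuity. Set
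$$\eps_k^2=\sup_{Z\in S_k\cap B_1}D_k(Z,20).$$
Then $\eps_k\to0$ by \eqref{eq:mono}, and $\eps_k^2\geq D_k(0,20)\geq D_k(0,20/k)>(1-1/k)\eps_k^2+k\Lambda_k$. Therefore $\eps_k>0$ and
\begin{equation}\label{eq:conical}
\Lambda_k=o(\eps_k^2),\qquad\int_{B_{2}}|X\cdot\nu|^2d\mu_k=o(\eps_k^2).
\end{equation}
Writing $Z=X-(X-Z)$, we also get
\begin{equation}\label{eq:invariant}
\int_{B_2}|Z\cdot\nu|^2d\mu_k\leq C\eps_k^2\qquad\text{for }Z\in S_k\cap B_1 .
\end{equation}
Fix $\varphi(X)=\phi(|X|^2)$, with $\phi$ smooth and nonincreasing, $\varphi=1$ on $B_{1/8}$ and $\spt\varphi\subset B_{1/4}$. We will prove that
\begin{equation}\label{eq:goal}
\int\varphi\,d\mu_k-\frac m2\int_{\R^n}\varphi\leq o(\eps_k^2).
\end{equation}
This is a contradiction. Indeed, integrating \eqref{eq:mono} in $\rho$ shows that the left-hand side is at least $cD_k(0,1/8)-C\Lambda_k\geq c\eps_k^2/2$, with $c>0$.

\medskip

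\noindent\textit{Step 1: blow-up over a plane.} In Steps 1 and 2, $\Cn$ is flat, with multiplicity $q=m/2$. Rotate so that $\{z=0\}$ minimises $\int_{B_{1/2}}\dist^2(X,P)\,d\mu_k$ among hyperplanes $P$ through $0$. Then $\int_{B_{1/2}}zx'\,d\mu_k=0$. Put
$$\delta_k=\eps_k+\Big(\int_{B_{1/2}}z^2d\mu_k\Big)^{1/2}\to0 .$$
Apply \eqref{eq:drift} to $w=|z|\zeta$, where $\zeta\geq 0$ equals $1$ on $B_2$ and is supported in $B_4$, and combine it with \eqref{eq:height}. At the origin, between the scales $1/8$ and $5$, this gives $|z|\leq C\delta_k$ on $M_k\cap B_5$. At $Z\in S_k\cap B_1$, between the scales $1$ and $\rho\leq1$, it then gives
\begin{equation}\label{eq:modulus}
|z-z(Z)|\leq C\delta_k\,\rho\log(e/\rho)\qquad\text{on }M_k\cap B_\rho(Z).
\end{equation}

By Proposition \ref{prop:comp}, over compact subsets of $B_1^n\setminus\Gamma$ the set $M_k\cap B_2$ consists of $q$ ordered graphs $u_{k,j}$. By \eqref{eq:pmc} and elliptic estimates, $u_{k,j}/\delta_k$ converge in $C^1_{\rm loc}$ to harmonic functions $v_1\leq\dots\leq v_q$. Let $G$ be the Kuratowski limit of the sets $\{(x',z/\delta_k):(x',z)\in M_k\cap B_2\}$. By \eqref{eq:modulus}, $G$ has exactly one point over each point of $\Gamma$. So the $v_j$ extend continuously to $B_1^n$ and agree on $\Gamma$. The projections of the measures $\mu_k$ converge to $q$ times Lebesgue measure, and hence
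\begin{equation}\label{eq:young}
\int f(x',z/\delta_k)\,d\mu_k\to\sum_j\int f(x',v_j(x'))\,dx'\qquad\text{for }f\in C_c(B_1^n\times\R).
\end{equation}

We claim that $\bar v=\sum_jv_j$ vanishes. Let $\zeta\in C_c^\infty(B_1^n)$. The field $\zeta e_z-zD\zeta$ has tangential divergence $-z\,{\rm tr}_{TM}D^2\zeta$. So \eqref{eq:first} and \eqref{eq:young} give $\int\bar v\Delta\zeta=0$. Next, \eqref{eq:radial} with $w=z\zeta$, together with \eqref{eq:conical}, gives $\int\bar v\,((n+1)\zeta+x'\cdot D\zeta)=0$. Thus $\bar v$ is harmonic and homogeneous of degree $1$, so it is linear. As $\int_{B^n_{1/2}}\bar v\,x'=0$, the claim follows. In particular,
\begin{equation}\label{eq:vzero}
v_j=0\ \text{ on }\Gamma\ \text{ for all } j,\qquad v_q\geq0 .
\end{equation}

\medskip

\noindent\textit{Step 2: the case $\delta_k\leq C\eps_k$.} For $\sigma>0$, test \eqref{eq:first} with $\zeta\,\sigma\delta_k\arctan(z/(\sigma\delta_k))\,e_z$, where $\zeta\geq0$ is supported in $B_1$ and equals $1$ on $B_{1/2}$. Using \eqref{eq:cacc} we get
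$$\int_{B_{1/2}\cap\{|z|\leq\sigma\delta_k\}}|\nabla z|^2d\mu_k\leq C\sigma\delta_k\int_{B_1}(|\nabla z|+\Lambda_k)\,d\mu_k\leq C\sigma\delta_k^2 .$$
By \eqref{eq:vzero}, the rest of $M_k\cap B_{1/2}$ stays at a positive distance from $\Gamma$, so $|\nabla z|\leq C(\sigma)\delta_k$ there. Since $\sigma$ is arbitrary,
\begin{equation}\label{eq:four}
\int_{B_{1/2}}|\nabla z|^4d\mu_k=o(\delta_k^2).
\end{equation}
By Taylor expansion,
\begin{align*}
\varphi(X)-\varphi(x',0)|\nu_z|&=\tfrac12\varphi|\nabla z|^2+\phi'(|X|^2)z^2+O(z^4+|\nabla z|^4)\\
&=\tfrac12\dv_M(\varphi ze_z)+O\big(|z|\,|X\cdot\nu|+z^4+|\nabla z|^4\big).
\end{align*}
So \eqref{eq:first}, \eqref{eq:conical} and \eqref{eq:four} give $\int\varphi\,d\mu_k=\int_{B_{1/3}}\varphi(x',0)|\nu_z|\,d\mu_k+o(\delta_k^2)$.

Choose $\sigma_k\to0$ so slowly that the integral in \eqref{eq:four} is $o(\sigma_k\delta_k^2)$. Call $X\in M_k\cap B_{1/3}$ \emph{good} if $\int_{B_\rho(X)}|\nabla z|^4d\mu_k\leq\sigma_k\rho^n$ for all $\rho\leq1/8$. By the Vitali covering lemma, the other points have measure $o(\delta_k^2)$. By Lemma \ref{lem:line}, for large $k$ no vertical line contains more than $q$ good points. The area formula now bounds $\int_{B_{1/3}}\varphi(x',0)|\nu_z|\,d\mu_k$ by $q\int_{\R^n}\varphi+o(\delta_k^2)$. This proves \eqref{eq:goal} in the present case.

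\medskip

\noindent\textit{Step 3: the set $\Gamma$ in the remaining cases.} From now on, either $\Cn$ is not flat, or it is flat and $\eps_k=o(\delta_k)$. We claim that $\Gamma=L\cap B_1$ for a subspace $L$ of dimension $n-1$. If $\Cn$ is not flat, this holds with $L$ its spine, by Proposition \ref{prop:comp}.

In the flat case, let $L$ be the span of $\Gamma$. By \eqref{eq:young}, $\sum_j\int_{B^n_{1/2}}v_j^2=1$, so $v_q\not\equiv0$. If $Z_k\in S_k$ converge to $Z\in\Gamma$, then $z(Z_k)=o(\delta_k)$ by \eqref{eq:vzero}, and \eqref{eq:invariant} gives $Z\cdot Dv_j=0$ off $\Gamma$. Since $v_j$ is continuous and vanishes on $\Gamma$, it is invariant along $L$. In particular it vanishes on $L$, and $\dim L<n$. If $\dim L\leq n-2$, then $\Gamma$ is removable, and $v_q\geq0$ is harmonic with $v_q(0)=0$, which is impossible. So $\dim L=n-1$, and each $v_j$ is linear on either side of $L$. If a point of $L\cap B_1$ were not in $\Gamma$, then $v_q$ would vanish near it by the maximum principle, hence everywhere. This proves the claim.

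Write $X=(x,y)\in\R^2\times\R^{n-1}$, with $L=\{x=0\}$, and $r=|x|$. We identify $x$ with $(x,0)$ and $y$ with $(0,y)$. In the flat case $x=(x_1,z)$. Fix a basis $\eta^1,\dots,\eta^{n-1}$ of $L$ in $B_{1/4}$, and points $Z_k^i\in S_k$ converging to $\eta^i$. After rotations that tend to the identity, $Z_k^i\in L$. In the flat case we use a rotation of size $o(\delta_k)$ followed by one that fixes $e_z$, so the $v_j$ do not change. By \eqref{eq:conical} and \eqref{eq:invariant},
\begin{equation}\label{eq:excess}
\int_{B_2}\big(|\nu_y|^2+|x\cdot\nu|^2+|\xi\cdot\nu|^2\big)d\mu_k\leq C\eps_k^2\qquad\text{for every }(\xi,\eta)\in S_k\cap B_1 .
\end{equation}

\medskip

\noindent\textit{Step 4: blow-up around $L$.} Let $B^+=\{p=(r,y):r>0,\ |p|<1\}$ and $e(\theta)=(\cos\theta,\sin\theta)$. By Proposition \ref{prop:comp}, the part of $M_k$ over a compact subset of $B^+$ consists of $m$ sheets $x=r\,e(\theta_{k,j}(r,y))$, where the $\theta_{k,j}$ converge in $C^2$ to constants. Dropping the indices, a sheet has area element $\mathsf a=(1+r^2|D\theta|^2)^{1/2}$ and normal
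$$\nu=\mathsf a^{-1}\big(e'(\theta)-r\theta_r\,e(\theta),\ -rD_y\theta\big).$$
We use this orientation, since the integrals that we compute on the sheets are even in $\nu$. The mean curvature bound reads $|\dv(r^2D\theta/\mathsf a)|\leq\Lambda_kr$. By \eqref{eq:excess}, $D\theta=O(\eps_k)$ in $L^2_{\rm loc}$. Let $c_{k,j}=\theta_{k,j}(1/2,0)$. By elliptic estimates,
$$r(\theta_{k,j}-c_{k,j})/\eps_k\to w_j\qquad\text{in }C^1_{\rm loc}(B^+).$$
Each $w_j$ is harmonic, because $\dv(r^2D(w_j/r))=r\Delta w_j$. On the $j$-th sheet,
\begin{equation}\label{eq:limits}
x\cdot\nu/\eps_k\to w_j-r\p_rw_j,\qquad \nu_y/\eps_k\to-D_yw_j .
\end{equation}
So $w=(w_1,\dots,w_m)$ is homogeneous of degree $1$, by \eqref{eq:conical}, and $w(1/2,0)=0$.

Define $N_k:\R^2\to\R^m$ by $(N_k\xi)_j=\xi\cdot e'(c_{k,j})$. On compact parts of the $j$-th sheet,
\begin{equation}\label{eq:xinu}
\xi\cdot\nu=(N_k\xi)_j+O(\eps_k|\xi|).
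\end{equation}
We claim that, uniformly in $\xi\in\R^2$,
\begin{equation}\label{eq:N}
\eps_k|\xi|\leq o(1)|N_k\xi|,\qquad\int_{B_{2\tau}(\eta)}|\xi\cdot\nu|^2d\mu_k\leq C\tau^n|N_k\xi|^2 .
\end{equation}
Here $\eta\in L\cap B_{3/4}$ and $\tau<1/20$, $k$ is large depending on $\eta$ and $\tau$, and $C$ is independent of them. If $\Cn$ is not flat, then $|N_k\xi|\geq c|\xi|$ and \eqref{eq:N} is clear. In the flat case, let $b_1,\dots,b_m$ be the slopes of $v_1,\dots,v_q$ on the two sides of $L$. Then
$$(N_k\xi)_j=\pm\big((1+o(1))\xi_2-(b_j+o(1))\delta_k\xi_1\big).$$
The $b_j$ are not all equal, since $\bar v=0$ and $v_q\not\equiv0$. So $|N_k\xi|\geq c(\delta_k|\xi_1|+|\xi_2|)$, which gives the first inequality. For the second, note that $|\xi\cdot\nu|\leq|\xi_1||\nabla z|+|\xi_2|$. Moreover $|z|\leq C\tau\delta_k$ on $M_k\cap B_{4\tau}(\eta)$ for large $k$, so \eqref{eq:cacc} applies.

In particular $N_k$ is injective. We may assume that its image converges to a two-dimensional subspace $W\subset\R^m$.

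\medskip

\noindent\textit{Step 5: the boundary values of $w$ lie in $W$.} Let $\eta\in L$ with $|\eta|\leq1/2$, and let $Z_k=(\xi_k,\eta_k)\in S_k$ converge to $\eta$. By \eqref{eq:excess}, \eqref{eq:xinu} and \eqref{eq:N}, $|N_k\xi_k|\leq C\eps_k$. Let $a\in W$ be a limit point of $N_k\xi_k/\eps_k$, and set $p_0=(0,\eta)$. From $D_k(Z_k,20)\leq\eps_k^2$, \eqref{eq:limits} and \eqref{eq:xinu} we obtain the Hardt--Simon inequality
$$\int_{B^+}\frac{|w-a-(p-p_0)\cdot Dw|^2}{|p-p_0|^{n+2}}\,dp\leq1 .$$
Use polar coordinates $p=p_0+R\vartheta$, with $\vartheta$ in the spherical cap of radius $\pi/4$ around $\p_r$, and put $f(R)=(w(p_0+R\,\cdot)-a)/R$. The inequality gives $\int_0^{1/4}R\|f'(R)\|^2_{L^2}\,dR\leq1$. Since $\|f(1/4)\|_{L^2}\leq C$, it follows that $\|f(R)\|_{L^2}\leq C\log(1/R)$. Interior estimates for harmonic functions now give
$$|w(r,\eta)-a|+r|Dw(r,\eta)|\leq Cr\log(1/r)\qquad\text{for } r\leq1/8,$$
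with $C$ independent of $\eta$. Hence, in $\{|p|<1/2\}$, $w$ belongs to $W^{1,2}$ and is continuous up to $\{r=0\}$, with boundary values in $W$. Taking $Z_k=Z_k^i$ shows that $w(0,\eta^i)=0$.

\medskip

\noindent\textit{Step 6: $w$ vanishes.} If $a\perp W$, the odd reflection of $a\cdot w$ is harmonic and homogeneous of degree $1$. So $a\cdot w$ is linear.

Let $a\in W$, and choose $\xi_k$ with $N_k\xi_k\to a$. Then $\eps_k|\xi_k|\to0$ by \eqref{eq:N}. Let $\zeta(r,y)$ be smooth, supported in $\{|p|<1/2\}$ and independent of $r$ for small $r$, with $\int\zeta(0,y)\,dy=0$. Testing \eqref{eq:first} with $\zeta\xi_k$ gives
$$\int\Big(\zeta_r\,\frac xr\cdot\xi_k-(D\zeta\cdot\nu)(\xi_k\cdot\nu)\Big)d\mu_k=O(\Lambda_k|\xi_k|)=o(\eps_k).$$
The first term is supported on the sheets, where $\mathsf a=1+O(\eps_k^2)$ and
$$e(\theta_{k,j})\cdot\xi_k=e(c_{k,j})\cdot\xi_k+(\theta_{k,j}-c_{k,j})(N_k\xi_k)_j+O(\eps_k^2|\xi_k|).$$
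As $\int_{B^+}\zeta_r=0$, this term contributes $\eps_k\int_{B^+}\zeta_r\,a\cdot w/r+o(\eps_k)$. For small $\tau$, we have $|D\zeta\cdot\nu|\leq C|\nu_y|$ in $\{r<\tau\}$. By \eqref{eq:excess} and \eqref{eq:N}, the second term contributes at most $C\tau^{1/2}\eps_k$ there, in absolute value. In $\{r>\tau\}$ it contributes $\eps_k\int_{\{r>\tau\}}rD\zeta\cdot D(a\cdot w/r)+o(\eps_k)$. Divide by $\eps_k$, let $k\to\infty$ and then let $\tau\to0$. We obtain
$$\int_{B^+}D\zeta\cdot D(a\cdot w)=0 .$$
By approximation in $W^{1,2}$, the condition that $\zeta$ be independent of $r$ for small $r$ can be dropped. So the weak normal derivative of $a\cdot w$ on $\{r=0\}$ is a constant $c$. The even reflection of $a\cdot w-cr$ is then harmonic and homogeneous of degree $1$, hence linear.

Thus $w$ is linear. It vanishes at $(1/2,0)$ and at the points $(0,\eta^i)$, so $w\equiv0$.

\medskip

\noindent\textit{Step 7: proof of \eqref{eq:goal}.} Cover $\{r<\tau\}\cap B_{3/4}$ by at most $C\tau^{1-n}$ balls $B_{2\tau}(\eta)$ with bounded overlap, where $\eta\in L\cap B_{3/4}$. For each of them, pick $Z_k=(\xi_k,\eta_k)\in S_k$ converging to $\eta$, and write
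$$x\cdot\nu=(X-Z_k)\cdot\nu-(y-\eta_k)\cdot\nu_y+\xi_k\cdot\nu .$$
Using $D_k(Z_k,20)\leq\eps_k^2$, \eqref{eq:N} and $|N_k\xi_k|\leq C\eps_k$, we get for large $k$
$$\int_{B_{2\tau}(\eta)}|x\cdot\nu|^2d\mu_k\leq C\tau^n\eps_k^2+C\tau^2\int_{B_{2\tau}(\eta)}|\nu_y|^2d\mu_k .$$
The sum over the balls is at most $C\tau\eps_k^2$. In $\{r\geq\tau\}$ we use \eqref{eq:limits} and $w\equiv0$. It follows that
\begin{equation}\label{eq:small}
\int_{B_{3/4}}|x\cdot\nu|^2d\mu_k=o(\eps_k^2).
\end{equation}

Finally we move the weight $\varphi$ away from $L$. Take $\chi\in C_c^\infty((\frac14,\frac12))$ with $\chi\geq0$ and $\int\chi=1$. Regarding $\varphi$ as a function of $(r,y)$, set
$$\tilde\varphi(r,y)=\chi(r)\int_0^\infty\varphi(s,y)\,ds,\qquad f(r,y)=\frac1r\int_0^r(\varphi-\tilde\varphi)(s,y)\,ds .$$
Then $f$ is non-negative, supported in $B_{3/4}$, and a smooth function of $(r^2,y)$. In particular $|Df\cdot\nu|\leq C(|x\cdot\nu|+|\nu_y|)$. We compute
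$$\dv_M(fx)=\varphi-\tilde\varphi+f|\nu_y|^2-(x\cdot\nu)(Df\cdot\nu).$$
By \eqref{eq:first}, \eqref{eq:excess} and \eqref{eq:small}, $\int\varphi\,d\mu_k\leq\int\tilde\varphi\,d\mu_k+o(\eps_k^2)$. On $\spt\tilde\varphi$ the $m$ sheets have $\mathsf a=1+o(\eps_k^2)$, because $w\equiv0$. Hence
$$\int\tilde\varphi\,d\mu_k=m\int_{B^+}\tilde\varphi+o(\eps_k^2)=\frac m2\int_{\R^n}\varphi+o(\eps_k^2).$$
This proves \eqref{eq:goal}, and with it Proposition \ref{prop:decay}. \qed

\section{From decay to regularity}\label{sec:final}

We now prove Theorem \ref{thm:reg}. By Proposition \ref{prop:mult}, we may assume that $M$ is a $\Lambda$-boundary in a ball that contains no junction point.

It suffices to show that $S=\emptyset$. Indeed, by Proposition \ref{prop:comp} and Lemma \ref{lem:graphs}, every tangent cone at a point of $\Sigma$ is then a non-flat element of $\St$. Its spine consists of singular points, so it has dimension at most $n-7$, and stratification gives the bound on $\Sigma$. If $n=7$, such a cone is regular away from its vertex, and the convergence to it is graphical there. So points of $\Sigma$ cannot accumulate.

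Suppose, then, that $S\neq\emptyset$, and let $\Theta_0=\inf_{S^*}\Theta$. By upper semicontinuity, $\Theta\geq\Theta_0$ on $S$.

\medskip

\noindent\textit{Finding an open book.} We use the following observation twice.
\begin{itemize}
\item[$(*)$] If blow-ups of $M$ centred at points of $S$ converge to a cone $\Cn$ with density $\Theta_0$ and $\dd(\Cn,\Bk)\leq\delta_0$, then $\Cn$ is an open book.
\end{itemize}
To see this, note that the rescaled sets $S$ accumulate only on the spine of $\Cn$. So Proposition \ref{prop:comp} applies off the spine, and (S3) and (S2) give the claim.

Choose points of $S^*$ whose densities tend to $\Theta_0$, and rescale about them at sufficiently small scales. A subsequence converges to a cone $\Cn$ as in $(*)$. So $\Cn$ is an open book with $m=2\Theta_0$ pages. Given $\sigma>0$, we may replace $M$ by one of these rescalings and assume that $M$ is defined in $B_{40}$, that $0\in S$, and that
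$$\Lambda+\dd(\mu_{Z,1},\Cn)+D(Z,30)\leq\sigma\qquad\text{for all }Z\in S\cap B_2 .$$
Here we have used \eqref{eq:mono}, and again that $S$ accumulates only on the spine.

\medskip

\noindent\textit{Iteration.} Let $R_0=2$ and $R_{j+1}=R_j-\kappa^j$, so that $R_j>1/2$. Put $e_j=\sup_{S\cap B_{R_j}}D(\cdot,20\kappa^j)$. Suppose that
\begin{equation}\label{eq:stay}
\dd(\mu_{Z,\kappa^i},\Cn)\leq\min\{\kappa/2,\delta_0\}\qquad\text{for all } Z\in S\cap B_{R_i}
\end{equation}
holds for $i\leq j$. For these $i$, Proposition \ref{prop:decay} gives $e_{i+1}\leq(1-\kappa)e_i+\sigma\kappa^{i-1}$. Hence $e_i\leq C\sigma(1-\kappa)^i$ for $i\leq j+1$. Since $D(Z,30\kappa^i)\leq e_{i-1}$ for $i\geq1$, summing \eqref{eq:drift} over the scales gives $\dd(\mu_{Z,\kappa^{j+1}},\Cn)\leq C\sqrt\sigma$ on $S\cap B_{R_{j+1}}$, with $C=C(n,K)$. So, if $\sigma$ is small, \eqref{eq:stay} holds for every $i$.

It follows that $D(Z,\rho)\leq C\rho^{2\alpha}$ for all $Z\in S\cap B_{1/2}$, with some $\alpha\in(0,1)$. Thus $\Theta(Z)=\Theta_0$. By \eqref{eq:drift}, the tangent cone $\Cn_Z$ at $Z$ is unique, and $\dd(\mu_{Z,\rho},\Cn_Z)\leq C\rho^\alpha$. By \eqref{eq:stay} and $(*)$, $\Cn_Z$ is an open book with $m$ pages. This has two consequences for points of $S\cap B_{1/2}$.
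\begin{itemize}
\item[(A)] If $Z_k\to Z$ in $S$ and $\rho_k\to0$, then $\mu_{Z_k,\rho_k}\to\Cn_Z$. Indeed, $Z\mapsto\Cn_Z$ is a uniform limit of continuous maps.
\item[(B)] In $B_{20\rho}(Z)$, each of $M$ and $Z+\spt\Cn_Z$ lies within $C\rho^{1+\beta}$ of the other, where $\beta=\alpha/(n+1)$. Indeed, by the lower bound on area ratios, a point of one rescaled support at distance $s\leq 1$ from the other forces $\dd\geq cs^{n+1}$.
\end{itemize}

\noindent\textit{First case: some $\Cn_{Z_0}$ is not flat.} We show that $Z_0$ is a junction point, contrary to the assumption. We work in a small neighbourhood of $Z_0$, and write $L_Z$ for the spine of $\Cn_Z$.

If $Z_k\to Z_0$ in $S$ and $\rho_k\to0$, then $(S-Z_k)/\rho_k\to L_{Z_0}$. This follows from (A): one inclusion comes from upper semicontinuity, and the other from Proposition \ref{prop:comp}. Hence $S$ is a Lipschitz graph, with small constant, over a closed subset $F$ of $Z_0+L_{Z_0}$. Moreover, $F$ is a neighbourhood of $Z_0$. Otherwise, take $y_k\notin F$ converging to $Z_0$, let $Z_k\in S$ lie over a nearest point of $F$, and let $\rho_k=\dist(y_k,F)$. Then the limit of $(S-Z_k)/\rho_k$ misses a point of $L_{Z_0}$.

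Let $Z,Z'\in S$ and $\rho=|Z-Z'|$. By (B), in $B_\rho(Z')$ each page of $Z'+\Cn_{Z'}$ lies within $C\rho^{1+\beta}$ of a union of $m$ hyperplanes that contain $Z+L_Z$. So it lies within $C\rho^{1+\beta}$ of one of them, with a larger $C$. Applying this to two transverse pages, we find that $(Z'+L_{Z'})\cap B_\rho(Z')$ lies within $C\rho^{1+\beta}$ of $Z+L_Z$. Thus $S$ is a $C^{1,\beta}$ submanifold of dimension $n-1$.

Let $X\in M\setminus S$, let $Z\in S$ be a nearest point, and let $d=|X-Z|$. By (A) and Proposition \ref{prop:comp}, $M\cap B_{d/2}(X)$ consists of graphs with small gradient over pages of $Z+\Cn_{Z_0}$. By (B), on each graph the angle around $Z+L_Z$ stays within $Cd^\beta$ of a set of $m$ values. By connectedness it stays within $Cmd^\beta$ of one value. Schauder estimates for \eqref{eq:pmc} then give
\begin{equation}\label{eq:curv}
|A|(X)\leq Cd^{\beta-1}.
\end{equation}
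Consider a page of $\Cn_{Z_0}$, with multiplicity $\ell$, contained in a hyperplane $P$. The corresponding local graphs are ordered, so they patch together into $\ell$ graphs over one side of the projection of $S$ onto $P$. This side is a $C^{1,\beta}$ domain. Integrating \eqref{eq:curv} shows that the graphs are $C^{1,\beta}$ up to their boundary, which is $S$. By Lemma \ref{lem:graphs}, away from $S$ they meet only at touching points. So $Z_0$ is a junction point.

\medskip

\noindent\textit{Second case: every $\Cn_Z$ is a hyperplane $P_Z$ with multiplicity $q=m/2$.} We show that $0\notin\Sigma$, which contradicts $0\in S$. Let $P_0=\{z=0\}$ and work near $0$. Let $F$ be the projection of $S$ onto $P_0$, and let $d=\dist(\cdot,F)$. The set $F$ is closed, and it is null by Proposition \ref{prop:mult}.

By (A), $M\subset\{|z-z(Z)|\leq\frac1{10}|x'-x'(Z)|\}$ for each $Z\in S$. Apply (A) and Proposition \ref{prop:comp} at scale $d$. They show that $M$ is the union of the graphs of continuous functions $u_1\leq\dots\leq u_q$, which agree on $F$. Off $F$ these are $C^2$ and distinct almost everywhere. As the region below $u_1$ is connected, they solve \eqref{eq:pmc} off $F$ with a single choice of sign.

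By (B), each graph has tangent plane $P_Z$ at $Z\in S$, and $|P_Z-P_{Z'}|\leq C|Z-Z'|^\beta$. Off $F$, (B) and Schauder estimates give $|D^2u_j|\leq Cd^{\beta-1}$. They also show that $Du_j$ is within $Cd^\beta$ of its value at a nearest point of $F$. Hence $u_j\in C^{1,\beta}$.

It remains to extend \eqref{eq:pmc} across $F$; compare the higher regularity step in \cite{BW}. Let $G_j=Du_j/\sqrt{1+|Du_j|^2}$ and $w=u_j-u_1\geq0$. Then $G_j-G_1=aDw$, where the matrix $a$ is uniformly elliptic and of class $C^{0,\beta}$, and $\dv(aDw)$ is bounded off $F$. Fix $x_0\notin F$, a nearest point $x_1\in F$, and $d_0=|x_0-x_1|$. In $B_{d_0}(x_0)$ write $w=w_1+w_2$, where $\dv(aDw_1)=0$ and $w_2$ vanishes on the boundary. Then $w_1\geq0$ and $w_1(x_1)=0$, while $|w_2|+d_0|Dw_2|\leq Cd_0^2$ by \cite[Section 8.11]{GT}. Harnack's inequality and the Hopf lemma for H\"older coefficients \cite{AN} give $w_1(x_0)\leq Cd_0|Dw_1(x_1)|$. Since $Dw(x_1)=0$, we obtain $w(x_0)\leq Cd_0^2$.

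Interior estimates now give $|G_j-G_1|\leq Cd$. Cutting off a test function in the layer $\{\tau<d<2\tau\}$ therefore produces an error of at most $C|\{\tau<d<2\tau\}|$, which tends to $0$ with $\tau$. So the difference of the equations \eqref{eq:pmc} for $u_j$ and $u_1$ holds weakly across $F$. The sum of all $q$ equations holds weakly too, by \eqref{eq:first} with $Y=\zeta(x')e_z$. Thus each $u_j$ solves \eqref{eq:pmc} across $F$, and is $C^2$ by Schauder theory. By Lemma \ref{lem:graphs}, $0\notin\Sigma$.

Both cases are impossible, so $S=\emptyset$. This proves Theorem \ref{thm:reg}, and hence Theorem \ref{thm:main}. \qed

\appendix
\section{Sharpness of the assumptions of Theorem \ref{thm:main}}

We prove the three parts of Theorem \ref{thm:sharp}.

\medskip

\noindent\textit{The Lipschitz condition.} We use accumulating catenoidal necks, as in Brakke's example \cite{Brak}. In $\R^2$, for $i\geq1$, let $p_i=(4^{-i},0)$, $\rho_i=4^{-i-1}$ and $a_i=e^{-1/\rho_i}$. The discs $B_{\rho_i}(p_i)$ are disjoint. Outside them set $u(x)=e^{-1/|x|}$, with $u(0)=0$. Inside them set
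$$u=0\ \text{ on }B_{a_i}(p_i),\qquad u(x)=a_i\,{\rm arccosh}\frac{|x-p_i|}{a_i}\ \text{ for }a_i\leq|x-p_i|\leq\rho_i/2 .$$
On the remaining annuli, interpolate between the two positive functions with a cut-off at scale $\rho_i$. Let $g_0=\dv(Du/\sqrt{1+|Du|^2})$ where $u>0$, and $g_0=0$ elsewhere. This function vanishes on each $B_{\rho_i/2}(p_i)$, and all its derivatives tend to $0$ at the origin, so it is smooth.

Let $\Om=\R^{n+1}$ and $E=\{(x,z):|z|<u(x)\}\times\R^{n-2}$. Away from $\{0\}\times\R^{n-2}$ the boundary is smooth, with mean curvature $-g_0$. A cut-off argument shows that $E$ is stationary for the energy $\En_0$ with potential $g_0$. At points of $\{0\}\times\R^{n-2}$ the tangent cone is a double hyperplane and necks accumulate. These points are not regular, touching or classical, so they form $\Sigma$, and (ii) is vacuous. Define
$$g=g_0+\omega(\dist(\cdot,E))-\omega(\dist(\cdot,\R^{n+1}\setminus E)).$$
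Since $g=g_0$ on $M$, the set $E$ is still stationary. For an ambient deformation with initial velocity $Y$,
$$\En(\psi_t(E))-\En(E)=\En_0(\psi_t(E))-\En_0(E)+\int_{\psi_t(E)\triangle E}\omega(\dist(\cdot,M)).$$
The difference of the energies $\En_0$ is $\frac12Q(Y)t^2+o(t^2)$, where $Q$ is the second variation. If $Y\cdot\nu\not\equiv0$, the last integral is at least $c|t|\,\omega(c|t|)$, which dominates $t^2$. Suppose that $Y\cdot\nu\equiv0$. The form $Q$ vanishes on tangential fields supported off $\Sigma$, and it is continuous for the $W^{1,2}(\mu)$ norm. A logarithmic cut-off around $\Sigma$ gives $Q(Y)=0$. So (i) holds in both cases.

\medskip

\noindent\textit{General contact sets.} Let $f\geq0$ be a smooth function on $\R$ whose zero set is a Cantor set. In $\R^3$ put
$$u(x)=x_1^2+f(x_2),\qquad E=\{|z|<u(x)\},\qquad g=\dv\frac{Du}{\sqrt{1+|Du|^2}} .$$
The singular set is $\{u=0,\ z=0\}$, a Cantor set of touching points. The outer normals of $E^\pm=\{\pm z<u\}$, extended independently of $z$, have divergence $-g$. By the divergence theorem, $E^+$ and $E^-$ minimise $\En$ under compact perturbations. Now $\chi_E=\chi_{E^+}+\chi_{E^-}-1$ almost everywhere, and the two boundaries meet in a null set. So the change of $\En(E)$ under a diffeomorphism is the sum of the changes for $E^+$ and $E^-$, and (i) holds.

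\medskip

\noindent\textit{The order $n$.} Let $E=E^+\cup E^-$ be the union of two unit balls tangent at $0$, and let $\Om=B_{1/2}$. By the same calibration, each ball minimises $\Per-n|\cdot|$ under compact perturbations in $\Om$. This gives (i).

Consider a volume-preserving coalescence or break-up deformation with speed at most $C_0$, extended by the identity, and let $B=\overline{B}_{2C_0t}$. Outside $B$, the sets $\Psi_t(\p E^\pm\setminus\{0\})$ are disjoint, properly embedded hypersurfaces. Since $\R^{n+1}\setminus B$ is simply connected, they bound sets $F^\pm$ in it, which agree with $E^\pm$ outside a compact subset of $\Om$. Up to null sets, $E_t\setminus B=F^+\triangle F^-$. Hence $|F^+|+|F^-|\geq|E|-|B|$, and
\begin{align*}
\Per(E_t)&\geq\Per(F^+)+\Per(F^-)-2\Hc^n(\p B)\\
&\geq\Per(E)+n\big(|F^+|+|F^-|-|E|\big)-2\Hc^n(\p B)\ \geq\ \Per(E)-Ct^n .
\end{align*}
So (ii) holds with $t^k$ in place of $t^n$, for every $k<n$. \qed

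\end{document}
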